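\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{ques}{Question}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{defi}[lemm]{Definition}

\def\NN{{\mathbb N}} \def\RR{{\mathbb R}} \def\CC{{\mathbb C}}
\def\DD{{\mathbb D}} \def\PP{{\mathbb P}} \def\ZZ{{\mathbb Z}}
\def\cA{{\cal A}} \def\cB{{\cal B}} \def\cH{{\cal H}}
\def\cU{{\cal U}} \def\cV{{\cal V}}
\def\eps{\varepsilon}
\def\vol{\operatorname{vol}}
\def\Leb{\operatorname{Leb}}

\title{Closed orbits of singular flows and the Artin--Mazur problem for vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Artin and Mazur proved in 1965 that, for a dense set of smooth maps, the number of isolated
periodic points grows at most exponentially with the period. The corresponding problem for
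vector fields has remained open.

We solve it on every closed manifold and in every $C^r$ topology, $1\le r\le\infty$. For almost
every analytic perturbation of an analytic vector field, all closed orbits are hyperbolic, and
their growth rate with respect to the period is at most the topological entropy.

The growth is still at most exponential when closed orbits are ordered by \emph{length}. This is
a stronger form of the Artin--Mazur property, since a short orbit may stay for a very long time
near the singular points. To obtain it we bound this time, and with it the local cocycles that Bonatti and da Luz attach
to the singular points, along all closed orbits.
\end{abstract}

\section{Introduction}

\subsection{General setting and historical background}

Counting periodic orbits is one of the oldest ways of measuring the complexity of a dynamical
system. For hyperbolic systems the count is exponential, and its rate is the topological entropy
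(see \cite{Bo} for flows). Artin and Mazur \cite{AM} found that an exponential upper bound needs
no hyperbolicity if one is allowed to perturb. They approximate a smooth map by an algebraic one
and count its isolated periodic points with B\'ezout's theorem. They also raised the same
question for diffeomorphisms and for vector fields.

For diffeomorphisms, much is known:
\begin{enumerate}
\item A dense set of $C^r$ diffeomorphisms has only hyperbolic periodic points, and at most
exponentially many of them \cite{K1}.
\item ``Dense'' cannot be replaced by ``residual'' when $r\ge2$ \cite{K2}. Fast growth also
occurs in analytic dynamics \cite{As} and in generic smooth families \cite{Be}.
\item From the probabilistic point of view, Kaloshin and Hunt \cite{KH} obtain the bound
$\exp(Cn^{1+\delta})$ for prevalent systems.
\end{enumerate}

For flows, the known exponential upper bounds rely on some form of hyperbolicity. The most
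recent ones concern multisingular hyperbolic sets \cite{PYYZ,Mo} and star flows \cite{MRW}. In the
other direction, the growth rate is at least the entropy for $C^1$-generic vector fields
\cite{WYZ}. Morales, Rego and Wen \cite{MRW} record the Artin--Mazur problem for vector fields
as open.

\subsection{Discussion of the difficulties}

\subsubsection{A substitute for B\'ezout's theorem}

The arguments of \cite{AM,K1} meet an immediate obstacle:

\vskip 2mm
\emph{the flow of an algebraic vector field is analytic, but it is seldom algebraic.}
\vskip 2mm

\noindent An analytic system of equations has no degree. However, the number of its solutions
with Jacobian at least $e^{-K}$ is bounded by a power of $K$. So a very weak quantitative form of
the Kupka--Smale theorem is enough for an exponential count.

For diffeomorphisms, such quantitative theorems are due to Yomdin \cite{Y1} and to Kaloshin and
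Hunt \cite{KH}. We borrow from them the random power series, the interpolation along an orbit,
the discretization, and the reduction of a recurrent orbit to a shorter one. Our counting
argument uses volumes of graphs, as in Gromov \cite{Gr}, and an inequality of
Chern--Levine--Nirenberg type. It is close in spirit to Yomdin's local estimates for analytic
maps \cite{Y2}, and to Burguet's bound for periodic points of surface diffeomorphisms with
exponents away from zero \cite{Bu}.

\subsubsection{One cocycle for each singular point}

The period of a closed orbit depends on the parametrization of the flow, while its length
depends only on the curve. Without singular points the two are comparable. With singular points,
infinitely many closed orbits may have bounded length (Section~\ref{s.example}).

Bonatti and da Luz \cite{BdL} treat the singular points of a flow one at a time. To each singular
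point $\sigma$ they attach a cocycle $h_\sigma$, which follows the speed of the flow near $\sigma$
and is trivial elsewhere. Products of these cocycles correct the linear Poincar\'e flow, and this
allows singular points of different indices to fit in one hyperbolic structure.

We also treat the singular points one at a time. A whole passage near $\sigma$
becomes one step of bounded geometry, and its duration, which $\log h_\sigma$ measures up to
constants, becomes the weight of that step. Along
a typical flow, large values of the cocycles can follow each other quickly only if the unstable
indices decrease. This makes heavy steps rare enough for an exponential count by length. The
count by period alone does not need this part of the argument.

\section{Presentation of the results}

\subsection{Random analytic perturbations}

Let $M$ be a closed real analytic manifold of dimension $d\ge2$, analytically embedded in the unit
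ball of $\RR^n$, with the induced metric. Let $\Pi_x$ be the orthogonal projection onto $T_xM$.
Let $\cA$ be the set of families $a=(a_\alpha)_{\alpha\in\NN^n}$ with $a_\alpha\in[-1,1]^n$, and let
$\PP$ be the product of the normalized Lebesgue measures.

We fix an analytic vector field $X$ and a number $\eta>0$, and we put
$$X_a=X+Y_a,\qquad Y_a(x)=\eta\,\Pi_x\sum_\alpha 4^{-|\alpha|}a_\alpha x^\alpha .$$
All the statements below hold for every $X$ and every $\eta$. So they describe prevalent analytic
vector fields, in the spirit of \cite{HSY}.

\subsection{Counting closed orbits}

A closed orbit is a regular periodic orbit, and its period is the minimal one.

\begin{theo}\label{t.length}
For $\PP$-almost every $a$, the singular points and the closed orbits of $X_a$ are hyperbolic, and
there is $C>0$ such that, for every $\ell>0$,
$$\#\{\text{closed orbits of $X_a$ of length}\le\ell\}\le Ce^{C\ell}.$$
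\end{theo}

The length is at most a constant times the period. So the count by period is also at most
exponential, and we can bound its rate.

\begin{theo}\label{t.period}
For $\PP$-almost every $a$,
$$\limsup_{T\to\infty}\frac1T\log^+\#\{\text{closed orbits of $X_a$ of period}\le T\}
\le h_{top}(X_a).$$
\end{theo}

The bound is sharp, since equality holds for Anosov flows \cite{Bo}.

Every closed smooth manifold has an analytic structure and an analytic embedding as above, and
analytic vector fields are $C^\infty$-dense. Letting $\eta$ tend to $0$ gives the answer to the
problem of Artin and Mazur.

\begin{coro}
Let $M$ be a closed smooth manifold and $1\le r\le\infty$. For a dense set of $C^r$ vector fields
on $M$, all singular points and closed orbits are hyperbolic, and the number of closed orbits grows
at most exponentially, both in the period and in the length.
\end{coro}

\subsection{Quantitative estimates along closed orbits}

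Let $\sigma$ be a hyperbolic singular point of a flow $\phi^t$. Let $g_\sigma$ be a continuous
function which is comparable to the distance to $\sigma$, and equal to $1$ outside a small
neighborhood of $\sigma$. On regular orbits we define
$$h^t_\sigma(x)=g_\sigma(\phi^t(x))/g_\sigma(x).$$
Near $\sigma$ the speed of the flow is comparable to $g_\sigma$. So, up to a bounded cocycle,
$h_\sigma$ is the \emph{local reparametrization cocycle} of \cite{BdL}.

The counting theorems rest on the following estimate.

\begin{theo}\label{t.quant}
For $\PP$-almost every $a$, the singular points of $X_a$ are hyperbolic and there is $C>0$ with
the following property. Consider a closed orbit of length $\ell$, and put
$Q=\exp(C\log^2(2+\ell))$. Then:
\begin{enumerate}
\item $|\log h^t_\sigma|\le Q$ along the orbit, for all $\sigma$ and $t$, and the period is at
most $Q$;
\item every eigenvalue $\lambda$ of the derivative of its Poincar\'e map satisfies
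$\big||\lambda|-1\big|\ge e^{-Q}$.
\end{enumerate}
\end{theo}

Our proof uses both analyticity and polynomials of unbounded degree.

\begin{ques}
Do Theorems~\ref{t.length} and~\ref{t.period} hold when $X$ is only $C^\infty$? Do they hold for
almost every polynomial vector field of a fixed degree, in a compact region of $\RR^d$?
\end{ques}

\section{Definitions and preliminaries}\label{s.prelim}

\subsection{Reduction to a small set of vector fields}

The fields $X_a$ extend holomorphically to a common complex neighborhood of $M$, with a common
bound. Let $\cH$ be the Banach space of bounded holomorphic vector fields on that neighborhood
which are real on $M$. The map $a\mapsto X_a\in\cH$ is continuous for the product topology.

\begin{lemm}
For almost every $a$, the singular points of $X_a$ are hyperbolic.
\end{lemm}
\begin{proof}
At any point, the coefficients with $|\alpha|\le1$ realize every $1$-jet of vector field. The
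$1$-jets of non-hyperbolic zeros form a finite union of submanifolds of codimension larger than
$d$. The lemma follows from parametric transversality and Fubini's theorem.
\end{proof}

Fix such a parameter $a_0$. Let $\cV\subset\cH$ be a small ball centered at $X_{a_0}$, and let $\cU$
be the set of $a$ such that $X_a$ lies in the concentric ball of half the radius. Countably many
sets $\cU$ cover almost all of $\cA$. So it is enough to prove the theorems for almost every
$a\in\cU$.

The letter $C$ denotes a large constant, which may change from line to line and is uniform on
$\cV$. Once a typical parameter $a$ has been fixed, $C$ may also depend on $a$.

\subsection{Passages and their depth}

For each singular point $\sigma$ we use an analytic chart $z=(z^s,z^u)$, adapted to the hyperbolic
splitting and centered at the continuation of $\sigma$. We write $u(\sigma)$ for the unstable
dimension. Using adapted norms, we put
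$$\|z\|=\max(|z^s|,|z^u|),\qquad V_\sigma(r)=\{\|z\|\le r\},$$
and we let $V^\CC_\sigma(r)$ be the corresponding complex box. We fix a small $\rho$ such that the
boxes $V_\sigma(10\rho)$ are disjoint. We take $g_\sigma=\|z\|/\rho$ on $V_\sigma(\rho)$ and
$g_\sigma=1$ elsewhere.

\begin{defi}
A \emph{passage} near $\sigma$ is a maximal orbit arc in $V_\sigma(\rho)$ which has finite duration.
Its \emph{depth} is $D=1+\log\max h_\sigma$, where the maximum is taken over its subarcs.
\end{defi}

For $\rho$ and $\cV$ small, the usual invariant cones give the following facts (see
\cite[Chapter 2]{SSTC}).
\begin{itemize}
\item[(P1)] Let $\Delta(t)$, $t_0\le t\le t_1$, be the difference of two real-time orbit arcs in
$V_\sigma^\CC(10\rho)$. Then
$$\|\Delta(t)\|\le\max\big(|\Delta^s(t_0)|,|\Delta^u(t_1)|\big).$$
In particular, on such an arc $\|z\|$ is maximal at an endpoint.
\item[(P2)] An orbit that leaves $V_\sigma(\rho)$ reaches $\partial V_\sigma(10\rho)$ in bounded
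time, with $|z^u|$ increasing. No closed orbit is contained in $V_\sigma(10\rho)$.
\item[(P3)] A passage of depth $D$ has length at most $C$, and its duration $t$ satisfies
$D/C\le1+t\le CD$. Its entry point is within $Ce^{-D/C}$ of $W^s_{loc}(\sigma)$, and its exit
point is within $Ce^{-D/C}$ of $W^u_{loc}(\sigma)$.
\end{itemize}
By (P2), an arc of length at most $m$, with $m\ge1$, meets at most $Cm$ passages. It spends time
at most $Cm$ outside the boxes $V_\sigma(\rho)$.

The local stable and unstable manifolds are graphs which depend smoothly on the vector field.
Their first variation is bounded by the $C^2$ norm, on $V_\sigma(4\rho)$, of the variation of the
field.

\subsection{Cross-sections}

We fix finitely many small analytic discs $\Sigma\simeq\{y\in\RR^{d-1}:|y|<3\}$, transverse to all
the fields of $\cV$. Each one is the central section of a flow box lying outside the
$V_\sigma(6\rho)$. By (P2), we can choose them so that every closed orbit meets the \emph{core}
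$\{|y|\le1\}$ of one of them. Successive crossings of $\Sigma$ are separated by a definite time
and a definite length.

We shall use Gronwall's inequality without further mention. Along an arc of duration at most $H$,
with $H\ge1$, the flow and the holonomies have derivatives of order at most $3$ bounded by
$e^{CH}$, with respect to the point and to the vector field. Holonomies between points of
$\{|y|\le5/2\}$ are defined on neighborhoods of size $e^{-CH}$.

\section{Polynomial perturbations concentrated at a point}\label{s.peak}

An analytic perturbation cannot have small support. In this section we show that it can imitate
a local perturbation of one strand of an orbit, at a controlled cost.

\subsection{Acting on one strand}

Fix a small $r_0>0$. Let $p$ be a point outside the $V_\sigma(6\rho)$. For a field of $\cV$, the
ball $B=B(p,r_0)$ lies in a flow box with coordinates $(s,y)$ centered at $p$, in which the field
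is $\partial/\partial s$. These coordinates are analytic with uniform bounds, and $B$ is disjoint
from the $V_\sigma(4\rho)$.

\begin{defi}
An orbit arc is \emph{$(m,\delta)$-simple at $p$} if it goes across $B$ exactly once along $y=0$,
and otherwise meets $B$ only along at most $m$ lines $y=y_j$, with $\delta\le|y_j|\le1$.
\end{defi}

\begin{lemm}\label{l.peak}
Let $0<\delta\le|y_j|\le1$ for $j=1,\dots,m$, with $\delta\le 1$, and let $K\ge(m+1)\log(3/\delta)$.
To each affine map $L\colon\RR^{d-1}\to\RR^d$ one can associate linearly a family $b=(b_\alpha)$,
supported in $|\alpha|\le CK$, with $\sum|b_\alpha|\le e^{CK}\|L\|$ and $Y_b=Z+Z'$, where:
\begin{itemize}
\item $Z$ is supported in $B$, and its $1$-jet vanishes along the lines $y=y_j$;
\item $\int Z(s,y)\,ds=L(y)+O(|y|^2)$;
\item $\|Z'\|_{C^2(M)}\le e^{-K}\|L\|$.
\end{itemize}
\end{lemm}
\begin{proof}
Assume $\|L\|\le1$. Let $k$ be an integer, chosen below. Put
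$$q(y)=\prod_{j=1}^m\frac{|y-y_j|^2}{|y_j|^2},\qquad
G(x)=\Big(1-\frac{|x-p|^2}8\Big)^{C_1k},$$
where $C_1$ is a large integer. Let $\chi\ge0$ be a smooth function supported in $B$ and equal to
$1$ on $B(p,r_0/2)$.

The function $I(y)=\int\chi G\,ds$ satisfies $I(0)\ge1/(Ck)$ and $|DI|\le Ck$. Let $\tilde L$ be the
$1$-jet at $0$ of $L/(Iq)$. Its norm is at most $Ck^3(m+1)/\delta$. In the coordinates $(s,y)$,
put
$$Z^0=q(y)\tilde L(y),\qquad Z=\chi GZ^0 .$$
The first two items hold.

Compose $Z^0$ with the analytic retraction of a neighborhood of $M$ onto $M$. Since $r_0$ is
small, this gives a holomorphic map from the complex ball $B_\CC(p,4r_0)\subset\CC^n$ to $\CC^n$,
bounded by $S=k^3e^{CK}$. Let $R$ be its Taylor polynomial of degree $k$ at $p$. Cauchy's estimates
give
$$\|R-Z^0\|_{C^2(B)}\le CS2^{-k},\qquad |R|\le Se^{Ck}\ \text{ on the polydisc of radius }8,$$
and the constant in the exponent does not depend on $C_1$. On $M\setminus B(p,r_0/2)$, the $C^2$ norm
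of $G$ is at most $Ck^2\exp(-C_1kr_0^2/32)$. So, for $C_1$ large, the field
$$Z'=\Pi(GR)-Z=\chi G\,(\Pi R-Z^0)+(1-\chi)G\,\Pi R$$
has $C^2$ norm at most $Ck^2S2^{-k}$. This is at most $e^{-K}$ if $k=\lceil C_2K\rceil$ with $C_2$
large.

Finally, $GR$ is a polynomial of degree at most $CK$, bounded by $e^{CK}$ on the polydisc of radius
$8$. Its coefficients, multiplied by $4^{|\alpha|}/\eta$, form the family $b$.
\end{proof}

\begin{rema}\label{r.variation}
Consider an arc of duration at most $H$ which is $(m,\delta)$-simple at $p$. To first order in
$\eps$, adding $\eps Z$ to the field amounts to inserting the map
$$(s,y)\mapsto(s,y)+\eps\big(L(y)+O(|y|^2)\big)$$
at the moment when the arc goes through $p$. The other strands contribute nothing to the variation
of the endpoint, or of the $1$-jet of the holonomy along the arc. The contribution of $Z'$ to these
variations is at most $e^{CH-K}\|L\|$.
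\end{rema}

\subsection{From transversality to probability}

\begin{defi}
Let $J$ be a smooth map from an open subset of $\cH$ to $\RR^q$, with $q\le d^2$, and let $K\ge1$.
We say that $J$ is \emph{$K$-regular at $a$} if:
\begin{itemize}
\item it is defined on the $e^{-K}$-neighborhood of $X_a$, and its first two derivatives are bounded
there by $e^K$;
\item its derivative at $X_a$ with respect to the coefficients $a_\alpha$, $|\alpha|\le K$, has a
right inverse of norm at most $e^K$.
\end{itemize}
\end{defi}

\begin{lemm}\label{l.proba}
For every Borel set $E\subset\RR^q$,
$$\PP\{a\in\cU:\ J\text{ is $K$-regular at }a,\ J(X_a)\in E\}\le e^{CK}\Leb(E).$$
\end{lemm}
\begin{proof}
At most $n(K+1)^n$ scalar coefficients are involved. By the Cauchy--Binet formula, at a $K$-regular
parameter some $q\times q$ minor of the derivative has modulus at least $e^{-CK}$. The number of
minors is at most $e^{CK}$, so we may fix one.

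Freeze all the other coefficients, and cut $[-1,1]^q$ into cubes of side $e^{-C'K}$, with $C'$
large. Suppose that a cube contains a $K$-regular parameter at which our minor is large. Then $J$
is injective on this cube, with Jacobian at least $e^{-CK}/2$. So the preimage of $E$ in the cube
has measure at most $2e^{CK}\Leb(E)$. We sum over the cubes and apply Fubini's theorem.
\end{proof}

\section{Bounding the local cocycles}\label{s.cocycles}

The goal of this section is the first item of Theorem~\ref{t.quant}. We begin with a quantitative
form of the absence of non-transverse saddle connections.

\begin{prop}\label{p.connection}
For almost every $a\in\cU$ there is $C$ with the following property. Suppose that an orbit has a
passage near $\sigma$ and a later passage near $\sigma'$, with $u(\sigma)\le u(\sigma')$. Suppose that
the arc between them has length at most $m$ and duration at most $H$, where $m,H\ge1$. Then one of
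the two passages has depth at most $CmH$.
\end{prop}
\begin{proof}
Write $u=u(\sigma)$ and $u'=u(\sigma')$. For $w\in\RR^u$ with $|w|=\rho$, let $\iota(w)$ be the point
of $W^u_{loc}(\sigma)$ with $z^u=w$. Write $W^s_{loc}(\sigma')$ as a graph $z^u=\psi(z^s)$, and put
$\Lambda(z)=z^u-\psi(z^s)\in\RR^{u'}$. Both $\iota$ and $\Lambda$ depend on the field. For an integer
$t$, consider the following function of the field:
$$J_{w,t}=\Lambda\big(\phi^t(\iota(w))\big).$$

Let $m$ and $H$ be integers and put $\gamma=e^{-C_*mH}$, where $C_*$ is a large constant. Let
$\cB(m,H)$ be the set of $a\in\cU$ for which there is an arc as in the statement that starts within
$\gamma$ of some $\iota(w)$ and ends within $\gamma$ of $W^s_{loc}(\sigma')$.

Fix a $\gamma$-dense subset of the sphere $|w|=\rho$, with at most $C\gamma^{-(u-1)}$ points. If
$a\in\cB(m,H)$, there are $w$ in this subset and an integer $t\le H+1$ such that
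$$|J_{w,t}(X_a)|\le\gamma e^{CH}.$$
Moreover the orbit of $\iota(w)$ follows the given arc within distance $\gamma e^{CH}$.

We claim that $J_{w,t}$ is $CmH$-regular at $a$. Let $p$ be the first point of the orbit of
$\iota(w)$ on $\partial V_\sigma(8\rho)$. Up to time $t$, this orbit goes through $B(p,r_0)$ at most
$Cm$ times. Suppose that a later strand contains a point $\phi^\tau(p)$ within $\delta$ of $p$. Then
$1/C\le\tau\le H+1$, and flowing back gives
$$|p-\phi^{-\tau}(p)|\le\delta e^{CH}.$$
But $p$ lies on the local unstable manifold, so the left side is at least $1/C$. Hence the arc is
$(Cm,e^{-CH})$-simple at $p$.

Apply Lemma~\ref{l.peak} with constant maps $L=v\in\RR^d$, and with $K$ a large multiple of $mH$.
The field $Z$ vanishes on the boxes of radius $4\rho$, so $\iota$ and $\Lambda$ vary by at most
$Ce^{-K}|v|$. By Remark~\ref{r.variation}, the variation of $J_{w,t}$ is the image of $v$ under a
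linear surjection with a right inverse of norm at most $e^{CH}$, plus an error at most
$e^{CH-K}|v|$. This proves the claim.

Lemma~\ref{l.proba} and the inequality $u'\ge u$ now give
$$\PP(\cB(m,H))\le C(H+1)\,\gamma^{-(u-1)}\,e^{CmH}\,(\gamma e^{CH})^{u'}\le e^{C'mH}\gamma .$$
The constant $C'$ does not depend on $C_*$. So we can make this bound smaller than $e^{-mH}$, which
is summable in $(m,H)$. By the Borel--Cantelli lemma, almost every $a$ has an $H_0$ such that
$a\notin\cB(m,H)$ for $H\ge H_0$. We apply this with $\max(H,H_0)$ in place of $H$, and conclude
by (P3).
\end{proof}

The duration $H$ still depends on the depths of the intermediate passages. We remove this
dependence by using the indices.

\begin{prop}\label{p.sparse}
For almost every $a\in\cU$ there is $C$ such that the numbers $E_j=\exp(C(j^2+1))$, $j\ge0$, have
the following property. Suppose that a passage near $\sigma$ is followed, after an arc of length at
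most $2^j$, by a passage near $\sigma'$. If both have depth larger than $E_j$, then
$u(\sigma)>u(\sigma')$.
\end{prop}
\begin{proof}
Take $a$ as in Proposition~\ref{p.connection}. For $j\in\ZZ$, let $F_j$ be the supremum of $1$ and of
the smaller of the two depths, over all pairs of passages with $u(\sigma)\le u(\sigma')$ separated by
an arc of length at most $2^j$. By (P2), $F_j=1$ for $j$ very negative.

Put $m=\max(1,2^j)$, and consider such a pair. Cut the arc between them into two halves of equal
length. Among the passages that begin in one half, those of depth larger than $F_{j-1}$ have
strictly decreasing unstable dimensions. So at most $2d$ intermediate passages have depth larger
than $F_{j-1}$.

Let $\theta_i=(C_1m^2)^iF_{j-1}$, with $C_1$ large. For some $i\le 2d$, no intermediate passage has
its depth in $(\theta_i,\theta_{i+1}]$.

Suppose that both passages of the pair have depth larger than $\theta_{2d+1}$. List, from the first
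to the second, all the passages of depth larger than $\theta_{i+1}$. Since $u(\sigma)\le u(\sigma')$,
the unstable dimension fails to decrease between two consecutive members of the list. All the
passages between these two have depth at most $\theta_i$. By (P3), the arc that separates them has
duration at most $Cm\theta_i$. Proposition~\ref{p.connection} gives $\theta_{i+1}<Cm^2\theta_i$, which
is false for $C_1$ large.

So $F_j\le(C_1m^2)^{2d+1}F_{j-1}$, and the proposition follows by induction.
\end{proof}

\begin{coro}\label{c.sparse}
For such a parameter, an arc of length at most $2^j$ meets at most $d$ passages of depth larger
than $E_j$. On a closed orbit of length at most $2^j$, every passage has depth at most $E_j$.
\end{coro}
\begin{proof}
The first assertion holds because the unstable dimensions decrease strictly. For the second,
compare a passage with its own repetition one period later.
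\end{proof}

Together with (P3), this proves the first item of Theorem~\ref{t.quant}.

\section{The multipliers of the closed orbits}\label{s.multipliers}

We now prove the second item of Theorem~\ref{t.quant}. We first treat almost closed arcs without
close intermediate returns. We then show that every closed orbit is such an arc.

\subsection{Simple almost closed arcs}

Put $\theta=1/(2d)$. For a large constant $C_*$, define
$$A_{-1}=1,\qquad A_j=C_*2^jA_{j-1}\quad(j\ge0).$$
Then $A_j\le\exp(C(j^2+1))$. Given an integer $H\ge1$, we write $\gamma_j=e^{-A_jH}$.

\begin{defi}
An \emph{arc of level $j$} goes from a point $x\in\Sigma$ with $|x|\le2$ to a point $x'\in\Sigma$,
has duration at most $H$, returns to $\Sigma$ at most $2^j$ times, and satisfies
$|x-x'|\le\gamma_j$. It is \emph{reduced} if all its intermediate crossings of $\Sigma$ are at
distance larger than $\gamma_{j-1}/2$ from $x$.
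\end{defi}

\begin{lemm}\label{l.reduced}
For almost every $a\in\cU$ there is $H_0$ such that the following holds for all $H\ge H_0$ and
$j\ge0$. If $\Phi$ is the holonomy along a reduced arc of level $j$ starting at $x$, then every
eigenvalue of $D\Phi(x)$ is at distance larger than $\gamma_j^\theta$ from the unit circle.
\end{lemm}
\begin{proof}
Fix $H$ and $j$, and write $\gamma=\gamma_j$. Suppose that the conclusion fails at $a$ for some arc.

Replace $x$ by a nearest point $\hat x$ of a fixed $\gamma$-dense subset of $\{|y|\le2\}$, which has
at most $C\gamma^{-(d-1)}$ points. The branch of the holonomy is determined by its duration, up to
a small fixed accuracy. So there are at most $CH$ branches. For each point and each branch,
consider the function of the field
$$J=\big(\Phi(\hat x)-\hat x,\ D\Phi(\hat x)\big).$$

Let $p$ be the point of the orbit of $\hat x$ at a small fixed time after $\Sigma$. Since $r_0$ is
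small, $B(p,r_0)$ lies in the flow box of $\Sigma$, downstream from $\Sigma$. The strands of the arc
through this ball come from $\hat x$ and from intermediate crossings. For $C_*$ large,
$\gamma e^{CH}\le\gamma_{j-1}/8$. So the arc of $\hat x$ is $(2^j,\gamma_{j-1}/C)$-simple at $p$.

Write $\Phi=\Phi_2\circ\Phi_1$, where $\Phi_1$ is the holonomy up to the section $s=0$ through $p$.
By Remark~\ref{r.variation}, the variation of $\Phi$ due to $Z$ has the same $1$-jet at $\hat x$ as
$$(D\Phi_2\circ\Phi_1)\cdot(L\circ\Phi_1),$$
for $L$ with values in the $y$-directions. This is a linear isomorphism between spaces of $1$-jets,
whose inverse has norm at most $e^{CH}$. So Lemma~\ref{l.peak} shows that $J$ is $K$-regular at $a$,
with $K=C2^jA_{j-1}H$.

Next we locate the value of $J$. Its first component has norm at most $\gamma e^{CH}$. Its second
component has norm at most $e^{CH}$ and is within $\gamma e^{CH}$ of $D\Phi(x)$. Comparing the
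characteristic polynomials, it has an eigenvalue within
$$\gamma^\theta+e^{CH}\gamma^{1/(d-1)}\le e^{C'H}\gamma^\theta$$
of the unit circle. On each ray from the origin in the space of matrices, this condition defines at
most $d-1$ intervals, of relative length at most $e^{CH}\gamma^\theta$. So $J(X_a)$ lies in a fixed
set of measure at most $e^{CH}\gamma^{d-1+\theta}$.

By Lemma~\ref{l.proba}, the probability of failure is at most
$$CH\gamma^{-(d-1)}\,e^{CK}\,e^{CH}\gamma^{d-1+\theta}
\le\exp\big((C'-\theta C_*)2^jA_{j-1}H\big).$$
The constant $C'$ does not depend on $C_*$. For $C_*$ large, the bound is at most $e^{-2^jH}$, which
is summable in $(j,H)$. The Borel--Cantelli lemma concludes.
\end{proof}

\subsection{Every closed orbit is a reduced arc}

Fix $a$ as in Lemma~\ref{l.reduced}, and increase $H_0$ so that $\sum_{j\ge-1}\gamma_j$ is small for
$H\ge H_0$. Consider a closed orbit of period $T$ and length $\ell$, and put
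$H=\max(H_0,\lceil T\rceil)$. One turn of the orbit, starting in the core of a section $\Sigma$, is
an arc of some level $j_0$ with $2^{j_0}\le C(1+\ell)$.

Suppose that an arc of level $j$ is not reduced. Then $j\ge1$, and some intermediate crossing lies
within $\gamma_{j-1}/2$ of its initial point. This crossing cuts the arc into two pieces. One of them
has at most $2^{j-1}$ returns, and its endpoints are within $\gamma_{j-1}/2+\gamma_j\le\gamma_{j-1}$ of
each other. So it is an arc of level $j-1$. The initial point moves by at most $\sum\gamma_j$
during this process, so it stays in $\{|y|\le2\}$.

We end with a reduced arc of some level $j\le j_0$, from $x$ to $x'=\phi^{t_0}(x)$, with $t_0\le T$.
Let $\Phi$ be its holonomy, and write $\gamma=\gamma_j$.

\begin{lemm}
One has $x'=x$.
\end{lemm}
\begin{proof}
For $0\le t\le2H$ we have $|\phi^{t+t_0}(x)-\phi^t(x)|\le\gamma e^{CH}$. Since $t_0\ge1/C$, adding
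these inequalities gives
$$|\phi^{it_0+t}(x)-\phi^t(x)|\le\gamma e^{CH}\qquad(0\le t\le t_0,\ \ 0\le it_0\le T).$$
Write $T=it_0+t$ with $0\le t<t_0$. Then $\phi^t(x)$ is within $\gamma e^{CH}$ of $x$. The arc is
reduced, so $t$ is within $\gamma e^{CH}$ of $0$ or of $t_0$.

Hence there is $k\ge1$ such that the points $x_i=\Phi^i(x)$, $0\le i\le k$, are defined, lie within
$\gamma e^{CH}$ of $x$, and satisfy $x_k=x$. The differences $v_i=x_{i+1}-x_i$, indexed by $\ZZ/k\ZZ$,
satisfy
$$|v_{i+1}-D\Phi(x)v_i|\le\gamma e^{CH}|v_i|.$$
By Lemma~\ref{l.reduced} and Cramer's rule,
$$\|(D\Phi(x)-\lambda)^{-1}\|\le e^{CH}\gamma^{-(d-1)\theta}\le e^{CH}\gamma^{-1/2}
\qquad\text{for }|\lambda|=1.$$
The Fourier transform on $\ZZ/k\ZZ$ then gives
$\|v\|_{\ell^2}\le e^{CH}\gamma^{1/2}\|v\|_{\ell^2}$. For $C_*$ large the factor is less than $1$, so
$v=0$.
\end{proof}

Thus $t_0=T$, and $\Phi$ is the Poincar\'e map of the closed orbit. Its multipliers are at distance
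at least $\gamma_{j_0}^\theta$ from the unit circle. That is,
\begin{equation}\label{e.gap}
\big||\lambda|-1\big|\ge\exp\Big(-(1+T)\,e^{C\log^2(2+\ell)}\Big).
\end{equation}
With the bound on $T$ from Section~\ref{s.cocycles}, this proves Theorem~\ref{t.quant}.

\section{Counting the closed orbits of a holomorphic chain}\label{s.chains}

This section involves no probability, and its constants depend only on $d$. We write $\DD_R$ for
the open polydisc of radius $R$, in whichever dimension is needed. For a complex manifold $Z$ of
dimension $p$, we write $\vol_R(Z)$ for the $2p$-dimensional volume of $Z\cap\DD_R$. When $p=0$, this
is the number of points.

\subsection{Slicing near a prescribed value}

\begin{lemm}\label{l.slice}
Let $Z$ be a closed complex submanifold of $\DD_R\subset\CC^k$, of dimension $1\le p\le2d$. Let $f$ be
holomorphic on $Z$, with $|f|\le4$. Let $0<\eps\le1/2$ and $0<\xi<R\le2$. Then $f$ has a regular
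value $w$, with $|w|\le\eps$, such that
$$\vol_{R-\xi}\big(f^{-1}(w)\big)\le Ck\,\xi^{-2}\log(1/\eps)\,\vol_R(Z).$$
\end{lemm}
\begin{proof}
Let $\chi\ge0$ be a product of cut-off functions of the coordinates, equal to $1$ on $\DD_{R-\xi}$
and compactly supported in $\DD_R$. Its Hessian has norm at most $Ck\xi^{-2}$. Let $\beta$ be the
standard K\"ahler form. For every regular value $w$, the Poincar\'e--Lelong formula
\cite[Chapter III]{De} gives
$$\int_{f=w}\chi\,\beta^{p-1}=\int_Z\log|f-w|\;dd^c\chi\wedge\beta^{p-1}.$$
Almost every $w$ is regular. The mean of $\log|f-w|$ over the disc $|w|\le\eps$ lies between
$\log\eps-1$ and $\log5$. So the mean of the left side is at most
$Ck\xi^{-2}\log(1/\eps)\vol_R(Z)$.
\end{proof}

\subsection{Chains of links}

\begin{defi}
A \emph{link of weight $\tau\ge2$} is a closed complex submanifold of
$\DD_2\times\DD_2\subset\CC^d\times\CC^d$ which is the graph of a holomorphic map $F$, defined on an
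open subset of $\DD_2$, with $\|DF\|\le e^\tau$ for the maximum norm.
\end{defi}

A link is closed, so one can continue $F$ along segments. This gives:
\begin{equation}\label{e.ball}
\text{if $z,F(z)\in\DD_{2-\xi}$, then $F$ is defined on the polydisc of radius $\xi e^{-\tau}$
around $z$.}
\end{equation}

Consider links $F_1,\dots,F_N$, of weights $\tau_1,\dots,\tau_N$. For an interval
$I\subset\{1,\dots,N\}$, put $\tau(I)=\sum_{i\in I}\tau_i$, and write $\tau$ for the total weight. A
\emph{block of level $j\ge1$} is an interval of the form $(k2^j,(k+1)2^j]\cap\{1,\dots,N\}$ with more
than $2^{j-1}$ elements. There are at most $2N/2^j$ blocks of level $j$.

\begin{prop}\label{p.count}
Suppose that every link has volume at most $V$. Let $\Psi\colon\DD_2\times\DD_2\to\CC^d$ be holomorphic
and bounded by $1$. Put $\psi(z)=\Psi(z,F_N\circ\dots\circ F_1(z))$, and let $K\ge1$. Consider the
zeros $z$ of $\psi$ such that $|\det D\psi(z)|\ge e^{-K}$ and such that $z$ and all its successive
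images lie in $\DD_1$. Their number is at most
$$(K+\tau)^C\;V^N\prod_{I\text{ block}}\tau(I)^C.$$
\end{prop}
\begin{proof}
For $I=(i_0,i_1]$, let $Z_I$ be the set of $(z_{i_0},\dots,z_{i_1})\in\DD_2$ such that
$z_i=F_i(z_{i-1})$ for all $i\in I$. It is a closed submanifold of dimension $d$, and a graph over
$z_{i_0}$. Put $R_j=3/2+2^{-j-1}$.

A block $I$ of level $j$ is the union of its two dyadic halves $I'=(i_0,i]$ and $I''=(i,i_1]$. We
claim that
\begin{equation}\label{e.merge}
\vol_{R_j}(Z_I)\le\tau(I)^C\,\vol_{R_{j-1}}(Z_{I'})\,\vol_{R_{j-1}}(Z_{I''}).
\end{equation}

Put $\xi=R_{j-1}-R_j$. Both $1/\xi$ and the number of coordinates are at most $C\tau(I)$. The product
$Z_{I'}\times Z_{I''}$ carries two copies $z_i$ and $z_i'$ of the middle variable. Apply
Lemma~\ref{l.slice} successively to the $d$ coordinates of $z_i'-z_i$, each time with margin
$\xi/(2d)$ and with $\eps=e^{-C_1\tau(I)}$, where $C_1$ is large. We get $w\in\CC^d$, with
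$|w|\le\eps$, such that the slice $W=\{z_i'-z_i=w\}$ satisfies
$$\vol_{R_j+\xi/2}(W)\le\tau(I)^C\,\vol_{R_{j-1}}(Z_{I'})\,\vol_{R_{j-1}}(Z_{I''}).$$

Let $\Gamma_w(z)$ be the point of $W$ with initial coordinate $z$. Let $z^*$ be the initial
coordinate of a point of $Z_I\cap\DD_{R_j}$, and put $r=\xi e^{-\tau(I)}/10$. By \eqref{e.ball}, the map
$(z,w)\mapsto\Gamma_w(z)$ is holomorphic for $|z-z^*|<r$ and $|w|<r$, with values in
$\DD_{R_j+\xi/2}$. For $C_1$ large, Cauchy's estimates give
$$\|D\Gamma_w(z^*)-D\Gamma_0(z^*)\|\le1/2$$
in Euclidean norm. Since $|D\Gamma_0v|\ge|v|$, we obtain $|D\Gamma_wv|\ge|D\Gamma_0v|/2$ for all $v$.
Now $\Gamma_0$ parametrizes $Z_I$, with one coordinate repeated, and $\Gamma_w$ is injective.
Integrating over $z^*$ gives $\vol_{R_j}(Z_I)\le4^d\vol_{R_j+\xi/2}(W)$. This proves
\eqref{e.merge}.

A truncated dyadic interval which is not a block coincides with its first half. So induction on
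the level shows that $Z=Z_{(0,N]}$ satisfies
$$\vol_{3/2}(Z)\le V^N\prod_{I\text{ block}}\tau(I)^C .$$

Let $z$ be one of the zeros to be counted. By \eqref{e.ball}, $\psi$ is holomorphic and bounded by
$1$ on the polydisc of radius $e^{-\tau}/10$ around $z$, and the corresponding points of $Z$ lie in
$\DD_{5/4}$. By Cauchy's estimates and the inverse function theorem, $\psi$ is injective on a ball of
radius $r'=e^{-C(K+\tau)}$ around $z$. Moreover the image of the ball of radius $r'/2$ contains all
$w$ with $|w|\le\eps'$, where $\eps'=e^{-C'(K+\tau)}$. These smaller balls are pairwise disjoint.

So, for every such $w$, our zeros are at most as many as the points of $Z\cap\DD_{5/4}$ where
$\Psi(z_0,z_N)=w$. Apply Lemma~\ref{l.slice} successively to the $d$ coordinates of $\Psi$. It gives
one $w$ for which this number is at most $(K+\tau)^C\vol_{3/2}(Z)$.
\end{proof}

\section{Growth of the closed orbits: proof of Theorems~\ref{t.length} and~\ref{t.period}}

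We fix a parameter $a$ for which the conclusions of Sections~\ref{s.cocycles}
and~\ref{s.multipliers} hold.

\subsection{From closed orbits to chains}

Fix a small time $t_*>0$ and put $f=\phi^{t_*}$. On each closed orbit, choose a \emph{base point} $x$
in the core of a section $\Sigma$. If $T$ is the period, put $\nu=\lfloor T/t_*\rfloor$. The point
$f^\nu(x)$ lies in the flow box of $\Sigma$, on the same flow line as $x$.

We shall choose integers $0=\nu_0<\dots<\nu_N=\nu$, and put $x_i=f^{\nu_i}(x)$ and
$n_i=\nu_i-\nu_{i-1}$. Around each $x_i$ we take an analytic chart from a uniform family. We
complexify it and rescale it, so that $\DD_1$ has size about $r$. There are two kinds of links.

\medskip
\noindent\emph{Steps of bounded duration.} Suppose that $n_i\le n_0$, where $n_0\ge2$ is given. Let
$F_i$ be $f^{n_i}$, read in these charts. For $r$ small, depending on $n_0$, the map $F_i$ is defined
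on $\DD_3$ and its derivative is within $1/10$ of a constant linear map. So its graph is a Lipschitz
graph, with small constant, over a linear subspace. Its intersection with $\DD_2\times\DD_2$ is a link
of weight $Cn_i$, whose volume is bounded by a constant depending only on $d$.

\medskip
\noindent\emph{Steps inside a passage.} Suppose that the arc from $x_{i-1}$ to $x_i$ lies in
$V_\sigma(\rho)$. For $r$ small, both charts map $\DD_2$ into $V^\CC_\sigma(2\rho)$. Consider the pairs
in $\DD_2\times\DD_2$ that are joined by an orbit arc of duration $n_it_*$ in the interior of
$V^\CC_\sigma(4\rho)$. By (P1), such arcs stay in $V_\sigma^\CC(2\rho)$. So this set is closed, and it is
a link of weight $Cn_i$. By (P1) again, both endpoints are uniformly Lipschitz functions of the
initial stable coordinate and the final unstable coordinate. So the volume of the link is bounded
\emph{independently of $n_i$}.

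\medskip
Let $(s,y)$ be the flow box coordinates of $\Sigma$. We define $\Psi$, up to a normalizing constant,
by
$$\Psi(z_0,z_N)=\big(s(z_0),\ y(z_N)-y(z_0)\big).$$
Consider another closed orbit, with the same $\Sigma$ and $\nu$, which follows the same links inside
$\DD_1$. Its base point is a zero of $\psi$. At that point, $\det D\psi$ equals $\det(D\Phi-\mathrm{Id})$
up to a factor bounded away from zero in terms of $r$, where $\Phi$ is its Poincar\'e map. So
Theorem~\ref{t.quant} and Proposition~\ref{p.count} bound the number of these orbits.

\subsection{Proof of Theorem~\ref{t.period}}

Fix a large integer $n_0$, and then $r$ as above. Take $n_i=n_0$ for all $i$, except that the last
step may be shorter.

Cover $M$ by sets of diameter much smaller than $r$ for the distance
$\max_{0\le t\le T}|\phi^t(x)-\phi^t(y)|$. Given $\eps>0$, for $T$ large this can be done with
$\exp((h_{top}+\eps)T)$ sets. Sort the closed orbits of period at most $T$ according to $\Sigma$, to
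$\nu$, and to a set of the cover containing the base point. There are at most
$CT\exp((h_{top}+\eps)T)$ classes. In each class, we build the links from one member. All the other
members follow them inside $\DD_1$.

We have $N\le T/(n_0t_*)+1$ and
$$\sum_{I\text{ block}}\log\tau(I)\le\sum_{j\ge1}\frac{2N}{2^j}\log(C2^jn_0)\le CN\log n_0,$$
where $C$ does not depend on $n_0$. The lengths are at most $CT$. So by \eqref{e.gap} we can take
$K=\exp(C\log^2T)$ for $T$ large. By Proposition~\ref{p.count}, each class has at most
$$\exp\Big(CT\,\frac{\log n_0}{n_0}+o(T)\Big)$$
members. We let $n_0\to\infty$ and $\eps\to0$. \qed

\subsection{Proof of Theorem~\ref{t.length}}

Hyperbolicity is given by Theorem~\ref{t.quant}. Consider a closed orbit of length at most $\ell$,
with $\ell\ge1$.

From $\{0,\dots,\nu\}$, delete each $k$ with $0<k<\nu$ such that $f^{k-1}(x)$, $f^k(x)$ and
$f^{k+1}(x)$ lie in the same box $V_\sigma(\rho)$. Let $\nu_0<\dots<\nu_N$ be the remaining integers.
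By (P2), since $t_*$ is small, a step with $n_i\ge2$ lies in a passage, and two such steps lie in
different passages. Every remaining point either lies outside the boxes $V_\sigma(\rho)$ or is next to
such a point. So $N\le C\ell$.

We use links of the first kind when $n_i=1$, and of the second kind otherwise. The radius $r$ is now
fixed, and all the links have volume at most $C$.

\begin{lemm}\label{l.sum}
One has $\sum_i\log\tau_i\le CN$ and $\sum_{I\text{ block}}\log\tau(I)\le CN$.
\end{lemm}
\begin{proof}
By (P3), every step has length at most $C$, and the weight of a step inside a passage is at most $C$
times the depth. We apply Corollary~\ref{c.sparse}, increasing the constant in $E_j$. Among any $2^j$
consecutive steps, at most $d$ have $\tau_i>E_j$. Moreover $\tau_i\le E_J$ for all $i$, where
$J=\lceil\log_2N\rceil$.

Let $j(i)$ be the least $j\ge0$ with $\tau_i\le E_j$. Then $j(i)\le J$, and
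$$\#\{i:j(i)=j\}\le CN2^{-j}\qquad\text{for all }j.$$
Hence $\sum_i(1+j(i))\log E_{j(i)}\le CN\sum_j2^{-j}(1+j)^3\le C'N$. This gives the first inequality.

For a block $I$ of level $j$,
$$\log\tau(I)\le j+\log E_j+\sum_{i\in I,\ j(i)>j}\log E_{j(i)}.$$
Summed over all blocks, the first two terms give at most $CN\sum_j2^{-j}(j^2+1)$. In the last term,
each $i$ appears at most $j(i)$ times. This gives the second inequality.
\end{proof}

Fix a finite partition of $M$ into cells of diameter much smaller than $r$. The \emph{itinerary} of
the closed orbit consists of $\Sigma$, the number $N$, the integers $n_1,\dots,n_N$, and the cells
containing $x_0,\dots,x_N$.

By Lemma~\ref{l.sum}, $\prod n_i\le e^{CN}$. The number of sequences of $N$ positive integers with this
property is at most
$$e^{2CN}\sum_{n_1,\dots,n_N}\ \prod_in_i^{-2}=\Big(e^{2C}\,\frac{\pi^2}6\Big)^N .$$
Since $N\le C\ell$, there are at most $e^{C\ell}$ itineraries.

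For each itinerary, build the links from one closed orbit. All the other closed orbits with this
itinerary follow them inside $\DD_1$. By Theorem~\ref{t.quant}, we can take both $K$ and the total
weight $\tau$ smaller than $\exp(C\log^2(2+\ell))$. By Proposition~\ref{p.count} and
Lemma~\ref{l.sum}, the number of these orbits is at most
$$\exp\big(C\log^2(2+\ell)+CN\big)\le e^{C'\ell}.$$
Multiplying by the number of itineraries finishes the proof. \qed

\section{An example with infinitely many short closed orbits}\label{s.example}

We end with a classical example, which shows why the local cocycles must be controlled.

Consider an analytic vector field in dimension three with a homoclinic loop to a saddle-focus
$\sigma$. Suppose that its eigenvalues are $-\lambda\pm i\omega$ and $\mu$, with $\omega\ne0$ and
$0<\lambda<\mu$. Shilnikov \cite{Sh} proved that the loop is accumulated by infinitely many closed
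orbits, each of which follows it once.

These orbits have bounded length, by (P3), while their periods tend to infinity. The cocycle
$h_\sigma$ is unbounded along them. So the count by length is infinite, although the singular point
is hyperbolic. Proposition~\ref{p.connection} says that a typical analytic vector field stays away
from such loops at a definite rate, and Lemma~\ref{l.sum} turns that rate into the exponential
bound.

\end{document}
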